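# Singular Riemannian foliations come from Lie groupoids, but singular foliations need not come from Lie algebroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every singular Riemannian foliation of a complete manifold is the orbit foliation of a Hausdorff Lie groupoid. No closedness or homogeneity assumption is needed. This solves an existence problem posed by Alexandrino, Inagaki, de Melo and Struchiner. We also construct a finitely generated involutive module of smooth vector fields that is not the image of the anchor of any Lie algebroid near the origin. This answers a question of Androulidakis and Zambon negatively. The leaves of the counterexample form a homogeneous singular Riemannian foliation.

## 1. Introduction

The term *singular foliation* has two standard meanings. It may mean a partition of a manifold into connected immersed submanifolds, the leaves, whose tangent spaces are spanned by smooth leaf-tangent vector fields. Such a partition is *Riemannian* if every geodesic perpendicular to one leaf is perpendicular to all leaves it meets [Mo]. The term may also mean a locally finitely generated involutive module of vector fields [AS]. Each meaning has a basic realization problem.

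**Problem 1** ([AIMS, Introduction]). Is every singular Riemannian foliation the orbit foliation of a Lie groupoid?

The answer is yes for regular and for homogeneous foliations. There are, however, infinitely many inhomogeneous examples even on Euclidean spaces [Ra]. The best previous results are the following.

- Alexandrino, Inagaki, de Melo and Struchiner [AIMS] realize the *linearized* foliation in a tube around a closed saturated submanifold of a stratum.
- De Melo, Ribeiro dos Santos and Struchiner [MSS] show that this recovers the original leaves exactly when the infinitesimal foliations are homogeneous. They also show that, when all infinitesimal foliations have closed leaves, the partition comes from a locally finitely generated module.
- Nahari and Strobl [NS] construct a Lie groupoid for one inhomogeneous example, the octonionic Hopf foliation of $\mathbb R^{16}$.

We solve the problem globally.

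**Theorem A.** *Let $\mathcal F$ be a singular Riemannian foliation of a complete connected Riemannian $n$-manifold $M$. There is a Hausdorff, second countable, source-connected Lie groupoid $\mathcal G\rightrightarrows M$ whose orbits are exactly the leaves of $\mathcal F$. Its Lie algebroid has rank $n+n^2$. For every stratum $\Sigma$, the orbits of the normal representation of $\mathcal G|_\Sigma$ on $\nu\Sigma$ are the leaves of the linearized foliation.*

In particular, every such $\mathcal F$ is the leaf partition of a locally finitely generated involutive module. The groupoid depends on choices. It cannot in general be proper, even when all leaves are compact [MSS, Corollary D].

**Problem 2** ([AZ, after Lemma 1.3]). Is every locally finitely generated involutive module of vector fields locally the image of the anchor of a Lie algebroid?

Lie algebroids have finite rank throughout. We say that an algebroid *induces* the image of its anchor.

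Androulidakis and Zambon gave a global counterexample, in which the number of generators is unbounded. They left the local case and the compact case open. Laurent-Gengoux, Lavau and Strobl [LLS] found an obstruction to algebroids of *minimal* rank. Davis, Hung, Ko and Qi [DHKQ] recently constructed algebroids for a much-discussed family of potential counterexamples. The survey [LLR, §3.1] calls the problem the most intriguing open question on singular foliations.

**Theorem B.**

1. *For every even $k\ge2$ there is an involutive module on $\mathbb R^{10}$, generated by eleven real analytic vector fields, such that every Lie algebroid inducing it near $0$ has rank $d$ with $\binom{d-1}{2}>k$.*
2. *There is a finitely generated involutive module of smooth vector fields on $\mathbb R^{11}\times\mathbb R$ that is not induced by a Lie algebroid on any neighbourhood of $0$. Its leaves are the orbits of $SO(11)$.*

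So Theorem A, which concerns partitions, fails for prescribed modules. The example in (2) uses flat functions. We do not settle the real analytic version of Problem 2.

**Methods.** For Theorem A we choose compatible tubes around the strata, in the spirit of Thom–Mather control data [Ma]. A variant of the frame bundle construction of [AIMS] gives nested groupoids on these tubes. We then attach the strata one at a time, in decreasing order of leaf dimension. Each step is a deformation to the normal cone (see [DS]) whose parameter is a sufficiently flat function of the distance to the stratum.

For Theorem B we use a trace argument to show that a curvature obstruction, related to that of [LLS], cannot be removed by adding boundedly many generators. Sections 7 and 8 are independent of Sections 2–6.

## 2. The linear model along a stratum

A set is *saturated* if it is a union of leaves. A function is *basic* if it is constant along the leaves.

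A diffeomorphism between open sets is *foliated* if it maps tangent spaces of leaves onto tangent spaces of leaves. If both sets are saturated, it then maps leaves onto leaves. The union of the conormal spaces of the leaves is closed in the cotangent bundle. Hence a diffeomorphism that is a $C^1_{\rm loc}$ limit of foliated diffeomorphisms is foliated.

If $D\subset A$ is a Lie subalgebroid over the same base, the bracket makes $A/D$ a $D$-module, the Bott representation.

Let $\Sigma_j$ be the union of the $j$-dimensional leaves, let $m$ be the largest leaf dimension, and put $M_j=\bigcup_{l\ge j}\Sigma_l$. Empty strata are ignored. Components of a stratum may have different dimensions, and are then treated separately. We use the following known facts.

**(S1)** [Mo, Chapter 6]. Each $M_j$ is open and dense. The set $\Sigma_j$ is a closed embedded submanifold of $M_j$, and $\mathcal F|_{\Sigma_j}$ is a regular Riemannian foliation.

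**(S2)** [Mo, Chapter 6], [AR, §2]. For $x\in\Sigma_j$, the normal space $\nu_xL_x$ of the leaf carries the infinitesimal foliation $\mathcal F_x$. This is a singular Riemannian foliation for the Euclidean metric. It is invariant under positive homotheties, and its leaves lie in spheres about $0$. Its point leaves form the subspace $T_x\Sigma_j\cap\nu_xL_x$, and it is the product of these points with a foliation of $\nu_x\Sigma_j$. Near $x$, the foliation $\mathcal F$ is the product of a plaque with $\mathcal F_x$, in a chart extending $\exp_x|_{\nu_xL_x}$.

**(S3)** The leaf closures form a singular Riemannian foliation $\overline{\mathcal F}$ [AR]. They are equidistant, and each has a tubular neighbourhood of constant radius [MR, Proposition 16].

By (S3), $M/\overline{\mathcal F}$ is a metric space, and saturated open or closed sets are unions of leaf closures. The distance to a closed saturated set is basic. Every cover of a saturated open set by saturated open sets has a subordinate smooth basic partition of unity.

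**Lemma 2.1.** *The gradient of a locally defined smooth basic function $f$ is tangent to the strata, and its local flow is foliated.*

*Proof.* The linear function $df_x(v)=\lim_{\lambda\to0^+}\lambda^{-1}(f(\exp_x\lambda v)-f(x))$ is basic for $\mathcal F_x$. On the sphere of radius $|\nabla f(x)|$ it has a unique maximum, at $\nabla f(x)$. This vector is therefore a point leaf, so it is tangent to the stratum. Thus the flow preserves the strata. On each stratum, $\nabla f$ is the gradient of a basic function for a regular Riemannian foliation, and so it is projectable. ∎

Fix $\Sigma=\Sigma_j$. Let $\pi:\nu\to\Sigma$ be its Euclidean normal bundle, and write $h_\lambda(v)=\lambda v$. The next lemma is a version of the semi-local model of [AIMS] for a whole stratum.

**Lemma 2.2.**

(a) *There is a singular foliation $\mathcal F^\nu$ of $\nu$, invariant under positive homotheties, for which the normal exponential map is a foliated diffeomorphism between saturated open neighbourhoods of $\Sigma$ in $\nu$ and in $M_j$. The neighbourhoods can be chosen naturally with respect to foliated isometries.*

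(b) *Locally, $\nu$ has isometric trivializations in which $\mathcal F^\nu$ is the product of $\mathcal F|_\Sigma$ with a singular Riemannian foliation of the Euclidean fibre.*

(c) *There is a metric partial connection on $\nu$ along $(T\mathcal F)^\perp\subset T\Sigma$ such that the horizontal lift of $\nabla f$ has foliated flow, for every local basic function $f$ on $\Sigma$.*

*Proof.* (a) Let $\rho$ be the distance to $M\setminus M_{j+1}$. Let $U$ be the interior of the set of points $x$ such that
$$\rho(x)<d(x,M\setminus M_j),\qquad d(x,y)=\rho(x)\ \text{ and }\ \rho(y)=2\rho(x)\ \text{ for some }y.$$
This is a neighbourhood of $\Sigma$, and it is saturated by (S3). A shortest geodesic from $\Sigma$ to $x\in U\setminus\Sigma$ still minimizes beyond $x$, so it is unique and has no focal point. Thus the normal exponential map identifies $U$ with a fibrewise star-shaped open subset of $\nu$.

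For $0<\lambda\le1$, the map $h_\lambda$ belongs to the flow of $-\frac12\nabla\rho^2$, so it is foliated. Its image $h_\lambda(U)$ is saturated. Indeed, if $y'$ lies on the leaf of $h_\lambda x$, choose $x'\in\overline{L_x}$ with $d(x',y')\le(1-\lambda)\rho(x)$. Since $\rho(y')=\lambda\rho(x')$, we get $y'=h_\lambda x'$. We can therefore extend $\mathcal F|_U$ by homotheties to $\nu$, with $U$ saturated.

We record a uniqueness property. Suppose that a local tubular neighbourhood embedding, inducing the identity on $\nu$, carries some homothety-invariant foliation to $\mathcal F$. Then that foliation is $\mathcal F^\nu$. Indeed, the transition map $\theta$ to the exponential chart is foliated, and $h_\lambda^{-1}\theta h_\lambda\to\mathrm{id}$ as $\lambda\to0$.

(b), (c) Apply uniqueness to the chart in (S2). It shows that $\mathcal F^\nu$ is a product in some linear trivialization. So $\pi$ maps leaves into leaves, and leaf-tangent fields on $\Sigma$ lift locally to linear leaf-tangent fields on $\nu$. These lifts preserve the fibre metric, because $|v|$ is basic.

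For a local basic function $f$ on $\Sigma$, the field $\nabla(f\circ\pi)$ on $U$ extends $\nabla f$, annihilates $\rho^2$, and has foliated flow. Hence its linearization
$$Y_f=\lim_{\lambda\to0}h_\lambda^*\nabla(f\circ\pi)$$
preserves the fibre metric and has foliated flow. By the chain rule, $Y_f$ is tensorial in $df$. This proves (c).

For (b), transport one fibre first by the flows of the $Y_f$, where $f$ runs through transverse coordinates, and then by the flows of linear leaf-tangent lifts. ∎

Identify linear vector fields on $\nu$ with derivations of $\nu$, and let $\mathfrak O(\nu)$ be the Lie algebroid of metric derivations. By (b), the linear fields tangent to $\mathcal F^\nu$ are the sections of a Lie subalgebroid $K\subset\mathfrak O(\nu)$. Their orbits form the *linearized foliation*.

Put $\mathfrak k=K\cap\mathfrak{so}(\nu)$. By (c), $[\Gamma K,Y_f]\subset\Gamma K$. So there is a splitting of $K$-modules
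$$\mathfrak O(\nu)/K\cong(T\Sigma/T\mathcal F)\oplus(\mathfrak{so}(\nu)/\mathfrak k).\tag{2.1}$$

## 3. Compatible tubes

Write $\nu_j,K_j$ for the objects attached to $\Sigma_j$. A *tube* for $\Sigma_j$ is a foliated diffeomorphism $\psi_j$ from a saturated open neighbourhood of $\Sigma_j$ in $\nu_j$ onto a saturated open set $U_j\subset M_j$, inducing the identity on $\Sigma_j$ and on its normal bundle. A tube determines

- a projection $\pi_j:U_j\to\Sigma_j$;
- a Euclidean bundle $V_j=\ker d\pi_j\cong\pi_j^*\nu_j$;
- a space $\mathfrak L_j=(\psi_j)_*\Gamma K_j$ of leaf-tangent vector fields on $U_j$.

Given a tube for $\Sigma_i$, we can choose a *cutoff pair* $(C_i,\chi_i)$. Here $C_i\subset U_i$ is a saturated neighbourhood of $\Sigma_i$, closed in $M_i$. The function $\chi_i:M_i\to[0,1]$ is smooth and basic, is supported in $U_i$, and equals $1$ on a saturated open set containing $C_i$.

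**Proposition 3.1.** *There are tubes such that, for $i<j$, at every point of $U_i\cap U_j$,*
$$V_j\subset V_i,\quad\text{and every germ of a field in }\mathfrak L_i\text{ is the germ of a field in }\mathfrak L_j.\tag{3.1}$$

*Proof.* Suppose that the tubes with indices $i<j$ have been constructed, and choose cutoff pairs for them. Write $\pi:\nu_j\to\Sigma_j$. For $X\in\mathfrak L_i$, let $X^\nu$ be its linearization along $\Sigma_j\cap U_i$. This is a local section of $K_j$.

Call a tube $\psi$ for $\Sigma_j$ *$i$-adapted* along a saturated set $S\subset\Sigma_j\cap U_i$ if, on a saturated open neighbourhood of $S$ in $\nu_j$,
$$\pi_i\psi=\pi_i\pi,\qquad\psi^*X=X^\nu\quad(X\in\mathfrak L_i).$$
Then (3.1) holds on the image of that neighbourhood.

Every such neighbourhood contains a saturated, fibrewise star-shaped one. There the condition says that the image of the Euler field lies in $V_i$ and commutes with $\mathfrak L_i$. By the induction hypothesis, an $i$-adapted tube is therefore $i'$-adapted along $S\cap U_{i'}$ for every $i'<i$.

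*Local existence.* Regard $U_i$ as a subset of $\nu_i$, and put $B=\Sigma_j\cap U_i$. Apply Lemma 2.2(a) in each Euclidean fibre of $\nu_i$, to the stratum of $(j-i)$-dimensional leaves. By Lemma 2.2(b) and the uniqueness property, the fibrewise normal exponential maps give a tube $\psi'$ over $B$. It is $i$-adapted, because the flows of sections of $K_i$ are foliated isometries between fibres.

*Gluing.* Start with any tube $\psi$ for $\Sigma_j$, and modify it for $i=0,\dots,j-1$ in turn. Suppose that it is already $i'$-adapted along $C_{i'}\cap\Sigma_j$ for all $i'<i$. With $\psi'$ as above, put
$$\theta=\psi^{-1}\psi',\qquad\theta_\lambda=h_\lambda^{-1}\theta h_\lambda,\qquad\theta_0=\mathrm{id}.$$
The maps $\theta_\lambda^{\pm1}$, for $0\le\lambda\le1$, are defined on a common saturated neighbourhood of $B$. They depend smoothly on $\lambda$ and map leaves onto leaves. Set
$$\Theta(v)=\theta_{\chi_i(\pi v)}(v),$$
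extended by the identity over $\Sigma_j\setminus\operatorname{supp}\chi_i$. Since $\chi_i\circ\pi$ is basic, $\Theta$ maps leaves onto leaves.

Solving $\Theta(v)=w$ amounts to solving
$$\lambda=F(\lambda,w):=\chi_i(\pi\theta_\lambda^{-1}w)$$
and putting $v=\theta_\lambda^{-1}w$. The function $F$ is basic in $w$, and it is independent of $\lambda$ for $w\in B$. So $\max_\lambda|\partial_\lambda F|<1$ on a saturated neighbourhood of $B$. There the equation has a unique solution $\lambda(w)$, which is smooth and basic.

It follows that every leaf closure in $\Sigma_j$ has a saturated neighbourhood which $\Theta$ maps diffeomorphically onto a saturated open set. The induced map on the metrizable space of leaf closures is a local homeomorphism fixing $\Sigma_j/\overline{\mathcal F}$ pointwise. As in the proof of the tubular neighbourhood theorem, it is injective on a neighbourhood of that subset. Hence a restriction of $\psi\Theta$ is a tube.

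This tube equals $\psi'$ near $C_i\cap\Sigma_j$, so it is $i$-adapted there. Now let $i'<i$. Along $C_{i'}\cap B$, both $\psi$ and $\psi'$ are $i'$-adapted. So every $\theta_\lambda$ preserves $\pi_{i'}\pi$ and the fields $X^\nu$, for $X\in\mathfrak L_{i'}$. So does $\Theta$, because $X^\nu(\chi_i\circ\pi)=0$. Away from $\operatorname{supp}\chi_i$ nothing has changed. Thus $\psi\Theta$ remains $i'$-adapted along $C_{i'}\cap\Sigma_j$.

At the end, (3.1) holds on saturated open sets $W_i\supset C_i\cap\Sigma_j$. Remove the relatively closed sets $C_i\setminus W_i$ from $U_j$, and replace each $U_i$, $i<j$, by $\operatorname{int}C_i$. ∎

## 4. Nested groupoids on the tubes

Let $\mathcal A$ be the Lie algebroid of derivations of the vector bundle $TM$. It is the Atiyah algebroid of the frame bundle, and has rank $n+n^2$.

Choose a Riemannian metric $g_j$ on $U_j$ extending the metric of $V_j$. Define $D_j\subset\mathcal A|_{U_j}$ as follows. A derivation at $x$ belongs to $D_j$ if it preserves $g_j$ and $V_j$ and if, for some $X\in\mathfrak L_j$, it has anchor $X_x$ and agrees on $V_j$ with the Lie derivative along $X$. Thus
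$$D_j=(K_j\ltimes U_j)\times_{TU_j}\mathfrak O(V_j^\perp),$$
which is a Lie subalgebroid. The image of its anchor lies in $T\mathcal F$, and equals $T\mathcal F$ along $\Sigma_j$. Put $N_j=\mathcal A/D_j$.

**Lemma 4.1.** *There is an isomorphism of $D_j$-modules*
$$N_j\cong\pi_j^*(T\Sigma_j/T\mathcal F)\oplus N_j',$$
*where $N_j'$ is isomorphic to a submodule of $TM\oplus\operatorname{End}(TM)$. The first projection is induced by the anchor followed by $d\pi_j$. In particular, $N_j$ has a $D_j$-invariant metric.*

*Proof.* Let $\mathcal A_0\subset\mathcal A$ consist of the derivations preserving $g_j$ and $V_j$. The orthogonal complement of $\mathfrak{so}(V_j)\oplus\mathfrak{so}(V_j^\perp)$ in $\operatorname{End}(TM)$ is an $\mathcal A_0$-invariant complement to $\mathcal A_0$ in $\mathcal A$. It remains to describe
$$\mathcal A_0/D_j\cong\mathfrak O(V_j)/(K_j\ltimes U_j).$$

Let $Q$ be the orthonormal frame bundle of $\nu_j$, and let $c$ be the rank of $\nu_j$. The map $(v,e)\mapsto(e,e^{-1}v)$ identifies the orthonormal frame bundle of $V_j$ with an open subset of $Q\times\mathbb R^c$. Lifts of linear flows fix the second coordinate. Hence
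$$\mathcal A_0/D_j\cong\pi_j^*(\mathfrak O(\nu_j)/K_j)\oplus V_j.$$
Now apply (2.1). The module $T\Sigma_j/T\mathcal F$ has an invariant metric by (S1). ∎

The algebroid $D_j$ defines a $GL_n$-invariant regular foliation on the frame bundle of $U_j$. Its normal bundle is the pullback of $N_j$, so it is Riemannian. Let $\mathcal D_j\rightrightarrows U_j$ be the quotient of its holonomy groupoid by the free and proper $GL_n$-action. This is a source-connected Lie groupoid integrating $D_j$.

A germ of an isometry is determined by its differential. So $\mathcal D_j$ acts faithfully on $TM\oplus N_j$. In particular, it is Hausdorff.

**Proposition 4.2.** *After shrinking the tubes, one can choose the metrics $g_j$ and splittings $\eta_j:N_j\to\mathcal A$ so that, on $U_i\cap U_j$ with $i<j$:*

(a) *$D_i\subset D_j$, and this inclusion integrates to an injective immersion $\mathcal D_i\to\mathcal D_j$;*

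(b) *the composite $N_j\xrightarrow{\eta_j}\mathcal A\to N_i$ is $D_i$-equivariant.*

*Proof.* We use induction on $j$. Choose cutoff pairs for the indices $i<j$.

(a) On $U_i\cap U_j$, let $g^{(i)}$ be the orthogonal sum of the metric of $V_j$ and the restriction of $g_i$ to the $g_i$-orthogonal complement of $V_j$. By (3.1), it is $D_i$-invariant. It is therefore also $D_{i'}$-invariant on the overlap with $U_{i'}$, for $i'<i$.

Start with any extension $g$ of the metric of $V_j$. For $i=0,\dots,j-1$ in turn, replace $g$ by
$$\chi_i\,g^{(i)}+(1-\chi_i)\,g.\tag{4.1}$$
The cutoffs are basic, so the resulting metric $g_j$ is $D_i$-invariant on $U_j\cap\operatorname{int}C_i$ for every $i<j$. Shrink $U_i$ to $\operatorname{int}C_i$. Then (3.1) gives $D_i\subset D_j$.

A $D_i$-path is a $D_j$-path, and its action on $TM\oplus N_i$ determines its action on $TM\oplus N_j$. This defines a Lie groupoid morphism $\mathcal D_i\to\mathcal D_j$. It is an immersion because it is injective on Lie algebroids.

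An arrow in its kernel acts trivially on $TM$ and on $N_j$. Since the anchor of $D_j$ is tangent to $\mathcal F$, the module $\pi_i^*(T\Sigma_i/T\mathcal F)$ is a quotient of $N_j$. By Lemma 4.1, the arrow acts trivially on $N_i$. Hence it is a unit.

(b) An invariant metric on $N_i$ gives a $D_i$-equivariant splitting $N_j\to N_i$ of the natural projection. Compose it with $\eta_i$ to get a splitting $\eta^{(i)}:N_j\to\mathcal A$. This satisfies (b) for $i$. By induction, it also satisfies (b) for every $i'<i$ on the relevant overlap. Choose new cutoff pairs, glue the $\eta^{(i)}$ as in (4.1), and shrink again. ∎

## 5. Attaching one stratum

For a representation $N$ of a Lie groupoid $\mathcal D$, write $\mathcal D\ltimes N$ for the semidirect product over the *same* base. Its arrows are the pairs $(d,u)$ with $u\in N_{\mathsf t(d)}$, and
$$(d,u)(d',u')=(dd',u+d\cdot u').$$
It has the same orbits as $\mathcal D$.

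**Proposition 5.1.** *Let $r:U\to[0,\infty)$ be smooth, and put $\Sigma=r^{-1}(0)$ and $U^*=U\setminus\Sigma$. Let $\mathcal D\rightrightarrows U$ and $\mathcal G^*\rightrightarrows U^*$ be Hausdorff source-connected Lie groupoids, with algebroids $D$ and $A^*$. Assume that $r$ is constant on the orbits of both. Suppose we are given*

- *a representation $N$ of $\mathcal D$;*
- *an injective immersive morphism $\iota:\mathcal D|_{U^*}\to\mathcal G^*$ over the identity;*
- *a bundle map $\sigma:N|_{U^*}\to A^*$ inducing an isomorphism of $D$-modules $N|_{U^*}\cong A^*/D$.*

*Then*
$$\mathcal G=\mathcal G^*\sqcup(\mathcal D\ltimes N)|_\Sigma$$
*has a Hausdorff Lie groupoid structure over $U$, with $\mathcal G^*$ open, such that:*

(a) *$\iota$ extends, by $d\mapsto(d,0)$, to an injective immersion $\mathcal D\to\mathcal G$;*

(b) *for some smooth function $t=f\circ r\ge0$ vanishing exactly on $\Sigma$, the map $(a,u)\mapsto a+t\sigma(u)$ extends to a vector bundle isomorphism $D\oplus N\to\operatorname{Lie}(\mathcal G)$;*

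(c) *in a chart around the arrows over $\Sigma$, the structure maps agree with those of $\mathcal D\ltimes N$ to infinite order along these arrows.*

Nothing is assumed about the behaviour of $\mathcal G^*$ as $r\to0$.

*Proof.* Put $\mathcal E=\mathcal D\ltimes N$. This is a vector bundle over $\mathcal D$. A star denotes restriction to $U^*$. We evaluate $r$ on arrows through the source map $\mathsf s$.

*Step 1: rescaled coordinates.* Choose a smooth map $e:N|_{U^*}\to\mathcal G^*$ that sends $N_x$ into $\mathsf s^{-1}(x)$, sends $0_x$ to $1_x$, and has fibre derivative $\sigma$ at $0_x$. Define
$$\Phi:\mathcal E^*\to\mathcal G^*,\qquad\Phi(d,u)=e(u)\,\iota(d).$$
This map commutes with $\mathsf s$. It is injective on the zero section and is a local diffeomorphism near it. Hence, on each compact subset of $\mathcal E^*$, the map $z\mapsto\Phi(\lambda z)$ is injective with invertible differential for all small $\lambda>0$.

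Let $\delta(a,b)=ab^{-1}$ denote division, and put $Z=\mathcal E\times_{\mathsf s,\mathsf s}\mathcal E$. Local inverses of $\Phi$ define a smooth map $\widehat\delta$ from a neighbourhood of the zero section of $Z^*$ to $\mathcal E^*$. It extends the division of $\mathcal D$ and satisfies
$$\Phi\circ\widehat\delta=\delta\circ(\Phi\times\Phi).$$
By Hadamard's lemma,
$$F(z,z',\lambda)=\lambda^{-1}\widehat\delta(\lambda z,\lambda z')$$
is smooth on a neighbourhood of $Z^*\times\{0\}$ in $Z^*\times\mathbb R$. Its value at $\lambda=0$ is the map that $\delta$ induces on normal bundles.

The normal groupoid of $\mathcal D^*$ in $\mathcal G^*$ (see [DS, §2.3.1]) is the semidirect product with the adjoint action on $A^*/D$. That action integrates the Bott representation. Since $\mathcal D$ is source-connected, it is the given action on $N$. So $F(\cdot,\cdot,0)$ is the division of $\mathcal E$. In particular, it extends smoothly to all of $Z$.

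*Step 2: the choice of $t$.* Exhaust $\mathcal E$ and $Z$ by compact sets $\mathcal E_k$ and $Z_k$, each contained in the interior of the next. Fix a metric on $Z$ and an embedding of $\mathcal E$ in a Euclidean space. Put $I_k=[\frac1{k+1},\frac1k]$.

For any numbers $\varepsilon_k>0$, a partition of unity gives a smooth function $f$, flat at $0$ and positive on $(0,\infty)$, with $\|f\|_{C^k(I_k)}\le\varepsilon_k$. Put $t=f\circ r$. By compactness, we can take the $\varepsilon_k$ so small that the following hold.

1. On $\mathcal E_k\cap r^{-1}(I_k)$, the map $z\mapsto\Phi(\lambda z)$ is injective with invertible differential for $0<\lambda\le\varepsilon_k$.
2. On $Z_k\cap r^{-1}(I_k)$, the map $F(\cdot,\cdot,t)$ is defined. Its derivatives of order at most $k$ differ from those of $F(\cdot,\cdot,0)$ by at most $k^{-k}$.

*Step 3: gluing.* The set
$$O=\bigcup_k\bigl(\operatorname{int}\mathcal E_k\cap\{r<1/k\}\bigr)$$
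is an open neighbourhood of $\mathcal E|_\Sigma$. A point of $O$ with $\frac1{k+1}\le r<\frac1k$ lies in $\mathcal E_k$.

The map $z\mapsto\Phi(tz)$ commutes with $\mathsf s$, and $t$ is constant on source fibres. By condition 1, it is an open embedding $O^*\to\mathcal G^*$. Glue $O$ to $\mathcal G^*$ along it. This makes $\mathcal G$ a second countable manifold.

It is Hausdorff. Points with different values of $r$ are separated by $r$. Points with equal values lie both in $O$ or both in $\mathcal G^*$.

The source map is a submersion, and the unit map is smooth. Since $t$ is constant on orbits, division in the chart $O$ is given by $F(z,z',t)$ off $\Sigma$ and by $F(z,z',0)$ over $\Sigma$. By condition 2, on compact subsets of $Z$ every derivative of $F(\cdot,\cdot,t)-F(\cdot,\cdot,0)$ vanishes faster than any power of $r$. So this formula defines a smooth map near $Z|_\Sigma$, with values in $O$. It agrees with the division of $\mathcal E$ to infinite order along $Z|_\Sigma$.

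Inversion, target and multiplication are composites of source, unit and division. This proves that $\mathcal G$ is a Lie groupoid, and also proves (c). In the chart $O$, the map $\iota$ is the zero section, which gives (a). Differentiating the gluing map along the source fibres at the units gives (b). ∎

## 6. Proof of Theorem A

By descending induction on $j$, we construct a Hausdorff source-connected Lie groupoid $\mathcal G_j\rightrightarrows M_j$ whose orbits are the leaves, together with a vector bundle isomorphism
$$\alpha_j:\mathcal A|_{M_j}\to\operatorname{Lie}(\mathcal G_j).$$
They will have the following property.

**(P$_j$)** For each $i<j$, over $U_i\cap M_j$, the restriction $\alpha_j|_{D_i}$ is the derivative of an injective immersive morphism $\iota_i:\mathcal D_i\to\mathcal G_j$. The induced isomorphism $N_i\to\operatorname{Lie}(\mathcal G_j)/\alpha_j(D_i)$ is $D_i$-equivariant.

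For $j=m$ we have $M_m=\Sigma_m=U_m$. Put $\mathcal G_m=\mathcal D_m\ltimes N_m$ and $\alpha_m(a+\eta_mu)=(a,u)$. Proposition 4.2 gives (P$_m$).

Suppose that $\mathcal G_{j+1}$ has been constructed. By (P$_{j+1}$), Proposition 5.1 applies to
$$U=U_j,\quad r=|\psi_j^{-1}|^2,\quad\mathcal D=\mathcal D_j,\quad N=N_j,\quad\mathcal G^*=\mathcal G_{j+1}|_{U_j\setminus\Sigma_j},\quad\sigma=\alpha_{j+1}\eta_j.$$
Glue the resulting groupoid over $U_j$ to $\mathcal G_{j+1}$. Both $U_j$ and $M_{j+1}$ are saturated, so we obtain a Hausdorff Lie groupoid
$$\mathcal G_j=\mathcal G_{j+1}\sqcup(\mathcal D_j\ltimes N_j)|_{\Sigma_j}$$
over $M_j$. It is source-connected. Its orbits in $\Sigma_j$ are those of $\mathcal D_j$, which are the leaves.

Choose a cutoff pair $(C_j,\chi_j)$, and put $\tau=\chi_jt+1-\chi_j$, with $t$ from Proposition 5.1. Define an endomorphism $S$ of $\mathcal A|_{M_j}$ by
$$S(a+\eta_ju)=a+\tau\,\eta_ju\qquad(a\in D_j,\ u\in N_j)$$
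on $U_j$, and by the identity elsewhere. It is invertible over $M_{j+1}$. By Proposition 5.1(b), $\alpha_{j+1}\circ S$ extends to an isomorphism $\alpha_j$ over $M_j$.

Let $i<j$. Over $(U_i\cap U_j)\setminus\Sigma_j$, the morphism $\iota_i$ equals the composite $\mathcal D_i\to\mathcal D_j\to\mathcal G_{j+1}$. Indeed, the two have the same derivative, and $\mathcal D_i$ is source-connected. By Propositions 4.2(a) and 5.1(a), it extends across $\Sigma_j$ as an injective immersion.

The map $S$ is the identity on $D_i$. By Proposition 4.2(b), and because $\tau$ is basic, it induces a $D_i$-equivariant endomorphism of $N_i$. So (P$_j$) holds over the dense set $M_{j+1}$, and by continuity over $M_j$.

Take $\mathcal G=\mathcal G_0$. Its algebroid has the rank of $\mathcal A$, namely $n+n^2$. By Proposition 5.1(c), its normal representation along $\Sigma_j$ factors through that of $\mathcal D_j$. The latter is generated by the linear fields in $\Gamma K_j$, so its orbits are the linearized leaves. ∎

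## 7. An algebraic obstruction

The notation from here on is independent of Sections 2–6. Let $\mathbb K$ be a field of characteristic zero, and fix an even integer $k\ge2$. Let
$$R=\mathbb K[[x_1,y_1,u_1,v_1,x_2,y_2,u_2,v_2]],$$
with maximal ideal $\mathfrak m$. For $a=1,2$, put
$$X_a=y_a\partial_{u_a}+x_a\partial_{v_a},\qquad s_a=u_ax_a-v_ay_a,$$
$$\gamma_a=\frac{(u_ax_a)^{k+1}-(v_ay_a)^{k+1}-s_a^{k+1}}{x_ay_as_a}.$$
The use of the quadric $s_a$ to produce many relations is suggested by Hartshorne's example in local cohomology [Ha].

Since $k+1$ is odd, $\gamma_a$ is a polynomial divisible by $u_av_a$. The derivations $X_1$ and $X_2$ commute. Moreover $X_a(u_ax_a)=X_a(v_ay_a)=x_ay_a$, so $X_as_a=0$ and
$$s_aX_a\gamma_a=(k+1)(u_a^kx_a^k-v_a^ky_a^k),\qquad X_a^k\gamma_a=(k+1)!\,(x_ay_a)^{k-1}.\tag{7.1}$$

Define
$$I=(x_1^k,y_1^k,x_2^k,y_2^k),\qquad J=\{f\in R:s_1f\in I,\ s_2f\in I\},$$
$$h=\gamma_1\gamma_2,\qquad b=X_2h,\qquad c=X_1X_2h.$$
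Both ideals lie in $\mathfrak m$ and are invariant under $X_1,X_2$. By (7.1), $c\in J$. The operators
$$L_1=X_1,\qquad L_2=X_2+b$$
satisfy $[L_1,L_2]=c$, so they commute on $R/J$.

**Lemma 7.1.** *Let $T=\mathbb K[z_1,z_2]/(z_1^k,z_2^k)$. There is a $\mathbb K$-linear map $\Psi:J\to T$ such that $\Psi(\mathfrak mJ)=0$, $\Psi L_a=z_a\Psi$, and $\Psi(c)$ has nonzero constant term.*

*Proof.* Let $\Lambda(f)$ be the coefficient of $\mu=(x_1y_1x_2y_2)^{k-1}$ in $f$. Let $f\in J$.

The monomials $u_a\mu$ and $v_a\mu$ are not in the monomial ideal $I$, so they do not occur in $s_af$. Hence $\mu/x_a$ and $\mu/y_a$ do not occur in $f$. This gives $\Lambda(\mathfrak mJ)=0$.

Next, $\Lambda(X_1^kf)$ depends only on the part $f_0\cdot(x_2y_2)^{k-1}$ of $f$ in which $f_0$ involves only the variables with index $1$ and has degree $k-2$ in $(x_1,y_1)$. The corresponding part of $s_1f$ is $s_1f_0\cdot(x_2y_2)^{k-1}$. None of its monomials lies in $I$, so $f_0=0$. By symmetry, $\Lambda(X_a^kJ)=0$ for both values of $a$.

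Now set
$$\Psi(f)=\sum_{0\le i,j<k}\Lambda\bigl(X_1^{k-1-i}X_2^{k-1-j}f\bigr)\,z_1^iz_2^j.$$
The $X_a$ preserve $\mathfrak mJ$, so $\Psi(\mathfrak mJ)=0$. The previous paragraph gives $\Psi X_a=z_a\Psi$. Since $b\in\mathfrak m$, also $\Psi L_a=z_a\Psi$. By (7.1), the constant term of $\Psi(c)$ is $\Lambda(X_1^kX_2^kh)=((k+1)!)^2$. ∎

**Proposition 7.2.** *Let $\mathcal P$ be an $R$-module presented with $r$ generators and $q$ relations. Suppose that it carries commuting $\mathbb K$-linear operators $\nabla_1,\nabla_2$ with*
$$\nabla_a(f\xi)=(X_af)\xi+f\nabla_a\xi.$$
*Suppose also that there is an $R$-linear surjection $\mathcal P\to R/J$ intertwining $\nabla_a$ with $L_a$. Then $r+q>k$.*

*Proof.* Suppose that $r+q\le k$. After eliminating redundant generators, we may write $\mathcal P=F/C$, where $F=R^r$ and $C\subset\mathfrak mF$ has at most $q$ generators.

Lift the $\nabla_a$ to operators on $F$ satisfying the same Leibniz rule. They preserve $C$, and $\Omega=[\nabla_1,\nabla_2]$ is an $R$-linear map $F\to C$. Since $X_aR\subset\mathfrak m$, they induce commuting endomorphisms $P_1,P_2$ of $\bar F=F/\mathfrak mF$.

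Lift the surjection to an $R$-linear map $\ell:F\to R$. Then $\ell(C)\subset J$, and
$$\beta_a=L_a\ell-\ell\nabla_a$$
is an $R$-linear map $F\to J$. The reduction $\bar\ell:\bar F\to\mathbb K$ is nonzero and satisfies $\bar\ell P_a=0$.

Expanding $[L_1,L_2]\ell$ gives
$$c\,\ell=\ell\Omega+(L_1\beta_2-\beta_2\nabla_1)-(L_2\beta_1-\beta_1\nabla_2).$$
Apply $\Psi$ and put $B_a=\Psi\beta_a$. We obtain an identity of linear maps $\bar F\to T$:
$$\Psi(c)\,\bar\ell=\Psi\ell\Omega+(z_1B_2-B_2P_1)-(z_2B_1-B_1P_2).\tag{7.2}$$

The subspace $W=\Psi\ell(C)$ has dimension at most $q$. For $\xi\in C$ we have $\beta_1\xi\in\mathfrak mJ$, so $z_1\Psi\ell\xi=\Psi\ell\nabla_1\xi$. Thus $W$ is invariant under the nilpotent operator $z_1$. It follows that $z_1^qW=0$, and therefore
$$W\subset z_1^{k-q}T\subset z_1^rT.$$

The joint generalized kernel of $P_1,P_2$ has a complement contained in $\operatorname{im}P_1+\operatorname{im}P_2$, on which $\bar\ell$ vanishes. So there is $e\in\bar F$ with $\bar\ell(e)=1$ and $P_1^re=P_2^re=0$. Define
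$$\varphi:T\to\bar F,\qquad\varphi(g)=g(P_1,P_2)\,e.$$
Then $\varphi z_a=P_a\varphi$ and $\varphi(W)=0$.

Compose (7.2) with $\varphi$ and take traces on $\bar F$. The right side becomes
$$\operatorname{tr}[P_1,\varphi B_2]-\operatorname{tr}[P_2,\varphi B_1]=0.$$
The left side becomes $\bar\ell(\varphi\Psi(c))$, which is the constant term of $\Psi(c)$. This contradicts Lemma 7.1. ∎

## 8. Proof of Theorem B

### 8.1. Eleven generators and unbounded rank

Consider
$$\sigma=(e^hs_1,\,s_2)\in R^2,\qquad\mathcal N=R\sigma+IR^2.$$
We have
$$X_1\sigma=(e^h\gamma_2\,s_1X_1\gamma_1,\ 0),\qquad X_2\sigma=b\,\sigma-(0,\ \gamma_1\,s_2X_2\gamma_2).\tag{8.1}$$
By (7.1), $\mathcal N$ is invariant under $X_1,X_2$. The map $f\mapsto f\sigma$ identifies $R/J$ with $\mathcal N/IR^2$, and intertwines $L_a$ with $X_a$.

Add two variables $w_1,w_2$, and write $p$ for the list of all ten variables. For a pair $n=(n_1,n_2)$, put
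$$\vec n=n_1w_1\partial_{w_1}+n_2w_2\partial_{w_2}.$$
Let $Z_1^{(k)},\dots,Z_{11}^{(k)}$ be the vector fields
$$X_1,\quad X_2,\quad\vec\sigma,\quad x_a^k\,w_i\partial_{w_i},\quad y_a^k\,w_i\partial_{w_i}\qquad(a,i\in\{1,2\}).$$
For pairs independent of $w$, we have $[\vec n,\vec n']=0$ and $[X_a,\vec n]=\overrightarrow{X_an}$. By (7.1) and (8.1), these eleven real analytic fields generate an involutive $C^\infty(\mathbb R^{10})$-module.

A *formal Lie algebroid* over $\mathbb K[[p]]$ is a free module of finite rank with a $\mathbb K$-bilinear Lie bracket and an anchor into the formal vector fields, satisfying the usual axioms.

**Proposition 8.1.** *Suppose that the image of the anchor of a formal Lie algebroid of rank $d$ is generated by $Z_1^{(k)},\dots,Z_{11}^{(k)}$. Then $\binom{d-1}{2}>k$.*

*Proof.* The anchor of an element $\xi$ is uniquely of the form
$$f_1(\xi)X_1+f_2(\xi)X_2+\overrightarrow{n(\xi)},\qquad n(\xi)\in\mathbb K[[p]]\cdot\mathcal N.$$
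The map $(f_1,f_2)$ is onto $\mathbb K[[p]]^2$, so its kernel $\mathcal B$ is free of rank $d-2$. Choose elements $e_a$ with anchor $X_a$. Taking anchors shows that $[\mathcal B,\mathcal B]$, $[e_a,\mathcal B]$ and $[e_1,e_2]$ all lie in $\mathcal B$.

Anchors of elements of $\mathcal B$ map $\mathbb K[[p]]$ into the ideal $(w_1,w_2)$. Hence
$$\mathfrak b=\mathcal B/(w_1,w_2)\mathcal B$$
is a Lie algebra over $R$, free of rank $d-2$. By the Jacobi identity, the operators $\nabla_a=[e_a,\cdot\,]$ are derivations of its bracket, and their commutator is inner. So they induce commuting operators on
$$\mathcal P=\mathfrak b/[\mathfrak b,\mathfrak b].$$
This module has $d-2$ generators and $\binom{d-2}{2}$ relations.

The map $\xi\mapsto n(\xi)|_{w=0}$ is a surjection $\mathfrak b\to\mathcal N$. It kills brackets and intertwines $\nabla_a$ with $X_a$. Composing with $\mathcal N\to R/J$ and applying Proposition 7.2 gives
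$$k<(d-2)+\binom{d-2}{2}=\binom{d-1}{2}.\qquad∎$$

Taking $\mathbb K=\mathbb R$ and Taylor series at the origin proves Theorem B(1).

### 8.2. The counterexample

Use coordinates $(p,\zeta,\tau)\in\mathbb R^{10}\times\mathbb R\times\mathbb R$. Let $\mathcal S$ be the module generated by the infinitesimal rotations of the variables $(p,\zeta)$. For a field $Z=\sum Z_i\partial_{p_i}$ on $\mathbb R^{10}$, put
$$\widehat Z=\zeta\sum_iZ_i\,(\zeta\partial_{p_i}-p_i\partial_\zeta)\in\mathcal S.$$
Where $\zeta\ne0$, this is $\zeta^2$ times the lift of $Z$ tangent to the spheres. Lifting preserves brackets, so
$$[\widehat Z,\widehat{Z'}]=\zeta^2\widehat{[Z,Z']}-2\langle Z,p\rangle\widehat{Z'}+2\langle Z',p\rangle\widehat Z.$$
Hence there are smooth functions $c_{ij}^{(k),l}(p,\zeta)$ with
$$[\widehat Z_i^{(k)},\widehat Z_j^{(k)}]=\sum_lc_{ij}^{(k),l}\,\widehat Z_l^{(k)}.$$

For $k=2,4,\dots$, choose smooth functions $\phi_k(\tau)$ with pairwise disjoint compact supports and $\phi_k(1/k)\ne0$. Scale them so that all the series $\sum_k\phi_kZ_i^{(k)}$ and $\sum_k\phi_kc_{ij}^{(k),l}$ converge in $C^\infty_{\rm loc}$. Put
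$$W_i=\sum_k\phi_k\widehat Z_i^{(k)}\in\mathcal S.$$
These fields annihilate $\tau$, and the supports of the $\phi_k$ are disjoint. Therefore
$$[W_i,W_j]=\sum_l\Bigl(\sum_k\phi_kc_{ij}^{(k),l}\Bigr)W_l.$$

Let $\omega=\exp\bigl(-1/(|p|^2+\zeta^2)\bigr)$, extended by zero, and define
$$\mathcal M=\langle W_1,\dots,W_{11}\rangle+\omega\mathcal S.$$
Since $[\mathcal S,\omega\mathcal S]\subset\omega\mathcal S$, this finitely generated module is involutive. Since $\omega\mathcal S\subset\mathcal M\subset\mathcal S$, its leaves are the $SO(11)$-orbits.

Suppose that a Lie algebroid of rank $d$ induces $\mathcal M$ near $0$. For a large even $k$, restrict it to the invariant hyperplane $\tau=1/k$, and take Taylor series at $p=\zeta=0$. The function $\omega$ is flat there. We obtain a formal Lie algebroid of rank $d$ over $\mathbb R[[p,\zeta]]$ whose anchor has image generated by the $\widehat Z_i^{(k)}$.

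We now restrict to a sphere whose radius $\varrho$ is a formal parameter. Let $\mathbb K=\mathbb R((\varrho))$. The substitution $\zeta\mapsto\varrho\sqrt{1-|p/\varrho|^2}$ defines a ring homomorphism
$$\vartheta:\mathbb R[[p,\zeta]]\longrightarrow\mathbb R[[p/\varrho,\varrho]]\subset\mathbb K[[p]].$$
If a formal vector field $Y$ annihilates $|p|^2+\zeta^2$, the chain rule gives
$$\vartheta\circ Y=Y'\circ\vartheta,\qquad\text{where }\ Y'=\sum_i\vartheta(Yp_i)\,\partial_{p_i}.$$

In a basis of the algebroid, apply $\vartheta$ to the structure functions and replace each anchor $Y$ by $Y'$. By the displayed identity, the algebroid axioms are preserved. We obtain a formal Lie algebroid of rank $d$ over $\mathbb K[[p]]$ whose anchor has image generated by the fields $\vartheta(\zeta)^2Z_i^{(k)}$.

The element $\vartheta(\zeta)$ is a unit of $\mathbb K[[p]]$. Proposition 8.1 therefore gives $\binom{d-1}{2}>k$ for all large even $k$, which is impossible. This proves Theorem B(2). ∎

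**Remark.** Multiply the generators of $\mathcal M$ by a compactly supported function of $|p|^2+\zeta^2+\tau^2$ that equals $1$ near $0$. This function is constant on the leaves, so the module stays involutive. It can then be placed in a chart of any $12$-manifold. Hence the question of [AZ] for compact manifolds also has a negative answer.

## References

- **[AIMS]** M. M. Alexandrino, M. K. Inagaki, M. de Melo, I. Struchiner, *Lie groupoids and semi-local models of singular Riemannian foliations*, Ann. Global Anal. Geom. 61 (2022); arXiv:1812.03614.
- **[AR]** M. M. Alexandrino, M. Radeschi, *Closure of singular foliations: the proof of Molino's conjecture*, Compos. Math. 153 (2017); arXiv:1608.03552.
- **[AS]** I. Androulidakis, G. Skandalis, *The holonomy groupoid of a singular foliation*, J. Reine Angew. Math. 626 (2009), 1–37.
- **[AZ]** I. Androulidakis, M. Zambon, *Smoothness of holonomy covers for singular foliations and essential isotropy*, Math. Z. 275 (2013); arXiv:1111.1327.
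- **[DHKQ]** A. Davis, C.-Y. Hung, S. Ko, K. Qi, *Finite-rank Lie algebroids for singular foliations of prescribed vanishing order*, arXiv:2608.07351.
- **[DS]** C. Debord, G. Skandalis, *Lie groupoids, pseudodifferential calculus and index theory*, arXiv:1907.05258.
- **[Ha]** R. Hartshorne, *Affine duality and cofiniteness*, Invent. Math. 9 (1970), 145–164.
- **[LLR]** C. Laurent-Gengoux, R. Louis, L. Ryvkin, *An invitation to singular foliations*, arXiv:2407.14932.
- **[LLS]** C. Laurent-Gengoux, S. Lavau, T. Strobl, *The universal Lie ∞-algebroid of a singular foliation*, Doc. Math. 25 (2020); arXiv:1806.00475.
- **[Ma]** J. Mather, *Notes on topological stability*, Bull. Amer. Math. Soc. 49 (2012), 475–506.
- **[Mo]** P. Molino, *Riemannian Foliations*, Progress in Mathematics 73, Birkhäuser, 1988.
- **[MR]** R. A. E. Mendes, M. Radeschi, *A slice theorem for singular Riemannian foliations, with applications*, Trans. Amer. Math. Soc. 371 (2019); arXiv:1511.06174.
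- **[MSS]** M. de Melo, L. Ribeiro dos Santos, I. Struchiner, *Reeb stability for singular Riemannian foliations*, arXiv:2611.33609.
- **[NS]** H. Nahari, T. Strobl, *The minimal Lie groupoid and infinity algebroid of the singular octonionic Hopf foliation*, arXiv:2412.21135.
- **[Ra]** M. Radeschi, *Clifford algebras and new singular Riemannian foliations in spheres*, Geom. Funct. Anal. 24 (2014), 1660–1682.
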